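# Open categorical enumerative invariants and large $N$ duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define open B-model categorical enumerative invariants (CEI) $F_{g,h}$ for a smooth projective Calabi–Yau 3-fold with a homologically trivial combination of spherical objects. We first establish open versions of the divisor, dilaton and string equations, and deduce Walcher's extended holomorphic anomaly equation. We then prove large $N$ duality for conifold transitions of compact Calabi–Yau 3-folds, in all genera and to all orders in the 't Hooft parameters. Up to a normalization depending only on the ranks, the closed CEI of the smoothing are the open CEI of the exceptional curves in the small resolution, summed over the number of holes.

## 1. Introduction

Costello [Co] proposed to define the B-model topological string through invariants of Calabi–Yau categories, which were made explicit in [CCT, CT]. Shen and Tu [ST] recently proved that these invariants satisfy the holomorphic anomaly equation of [BCOV]. That equation governs a single deformation family. Large $N$ duality [GV, CIV, DV] predicts a relation between different families. It says that placing $N$ branes on a rigid rational curve has the same effect as replacing the curve by a 3-sphere of period $g_sN$. The aim of this paper is to construct the open amplitudes in this prediction, and to prove it for compact Calabi–Yau 3-folds.

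### 1.1. Open B-model CEI

A *Calabi–Yau 3-fold* will be a smooth projective complex 3-fold $Y$ with a volume form $\Omega$ and with $H^1(\mathcal O_Y)=H^2(\mathcal O_Y)=0$. A *brane* on $Y$ is a collection $E=(E_1,\dots,E_k)$ of spherical objects of $D^b(Y)$ with $\operatorname{Ext}^*(E_i,E_j)=0$ for $i\neq j$. The homologically trivial combinations form the vector space
$$W=\Big\{t\in\mathbb C^k:\ \sum_i t_i\operatorname{ch}(E_i)=0\Big\}.$$

The brane determines an extension
$$0\to W^*\to\widehat H\to H^3(Y,\mathbb C)\to0$$
and a lift $F^2\subset\widehat H$ of $F^2H^3(Y)$. In families, $\widehat H$ carries a flat connection, which encodes the infinitesimal Abel–Jacobi invariant of $E$.

A *polarization* is a pair $(U,y_0)$. Here $U\subset\widehat H$ is an isotropic complement to $F^2\oplus W^*$, and $y_0\in U$ pairs nontrivially with $\Omega$. Only the line through $y_0$ matters. Without a brane, a polarization is a splitting of the Hodge filtration in the sense of [ST].

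For $2g-2+h>0$ we shall define
$$F^{Y,E}_{g,h}\in\operatorname{Sym}^hW^*.$$
It is computed from a cyclic model of $D^b(Y)$, using string vertices of total genus $g$ in which $h$ inputs are holes ending on the brane. For $h=0$ it is the closed invariant $F_g^Y$ of [ST].

### 1.2. Large $N$ duality

Let $X_0$ be a smoothable projective 3-fold with $k$ nodes, and let $\pi:Y\to X_0$ be a small resolution by a Calabi–Yau 3-fold. The exceptional curves $C_i$ give a brane $E_i=\mathcal O_{C_i}(-1)$. We shall see that $\widehat H\cong H^3(X_0,\mathbb C)$, with $W^*$ spanned by the vanishing cycles. Hence a polarization $(U,y_0)$ of $(Y,E)$ gives a polarization $(U\oplus W^*,y_0)$ of every nearby smoothing $X$. This is a conifold frame.

The deformation space of $(X_0,\Omega)$ has coordinates $(z,t)$. Here $z$ denotes the periods of $\Omega$ along $U$, and $t\in W$ is given by the suitably oriented vanishing spheres:
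$$t_i=(2\pi\sqrt{-1})^{-2}\int_{S_i}\Omega .$$
The locus $t=0$ is the deformation space of $(Y,\Omega)$. Through the intersection form, each $x\in\widehat H$ defines a constant vector field $\partial_x$ in the $z$-directions.

**Theorem 1.1.** *There is a polydisc around $(X_0,\Omega)$, independent of $g$, on which the following hold.*

1. *For $g\ge2$ the series $\sum_hF^{Y,E}_{g,h}(z;t)$ converges. Away from the discriminant,*
$$F_g^X(z,t)=\Pi_g(t)+\sum_{h\ge0}F^{Y,E}_{g,h}(z;t),\tag{1.1}$$
*where $\Pi_g$ is independent of $z$ and homogeneous of degree $2-2g$.*
2. *For all $g\ge0$ and $x\in\widehat H$, the function $\partial_xF_g^X$ extends holomorphically across the discriminant, and*
$$\partial_xF^X_g(z,t)=\sum_{h\ge0}\partial_xF^{Y,E}_{g,h}(z;t).$$

When $2g-2+h\le0$ only the derivatives of $F_{g,h}$ are defined; see Section 5.3.

Put $t=g_sN$. Then $g_s^{2g-2}\Pi_g(t)=\Pi_g(N)$ depends neither on the coupling nor on the moduli, so it only normalizes the partition function. The other terms of (1.1) form the 't Hooft expansion $\sum g_s^{2g-2+h}F_{g,h}(z;N)$. In genus zero, the theorem recovers the periods of $X$ dual to $z$ from planar diagrams on $Y$.

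For example, a general quintic containing a plane has $16$ nodes, and $\dim W=15$. The theorem then describes the B-model of nearby quintics, in all $101$ moduli, by branes on a 3-fold with $h^{2,1}=86$.

*Remark 1.2.* Most work on this duality concerns noncompact geometries. In the compact case, Diaconescu, Donagi, Grassi and Pantev [DDGP] treated genus zero to first order in $t$, using mixed Hodge structures. See also [LLW] for genus zero.

For a 3-fold with one node, Căldăraru, Fang and Tu [CFT] proved that the only pole of $F_g^X$ is $a_gt^{2-2g}$, and that its constant term is the CEI of a small resolution. This is the analogue of the term $h=0$ in (1.1). We borrow from them the use of monodromy invariant insertions in a cyclic model of the whole degeneration.

We do not evaluate $\Pi_g$. Physically it comes from the volume of $\prod U(N_i)$.

### 1.3. Walcher's extended holomorphic anomaly equation

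Let $\mathcal Y\to M$ be a miniversal family of Calabi–Yau 3-folds with a family of branes whose cohomology sheaves are flat over $M$. The brane need not come from a transition. Let $\mathbb L$ be the vacuum line bundle, and let $D$ be the $(1,0)$-connection on $\mathbb L$ and on $T_M\otimes\mathbb L\cong H^{2,1}$ given by the Hodge decomposition.

Fix a flat real structure on $\widehat H$ lifting that of $H^3$. These exist locally. With the polarization $(\overline{F^2},\overline\Omega)$, the invariants become smooth sections $F_{g,h}$ of $\mathbb L^{2g-2+h}\otimes\operatorname{Sym}^hW^*$. The antiholomorphic variation of $\overline{F^2}$ has components along $F^2$ and $W^*$. These are the conjugate Yukawa coupling $\overline C$ and the conjugate infinitesimal invariant $\overline\Delta$; see (6.1).

**Theorem 1.3.** *For $2g-2+h>0$, the open CEI satisfy Walcher's equation [Wa]:*
$$\bar\partial F_{g,h}=\frac12\,\overline C\diamond\Big(DDF_{g-1,h}+\sum DF_{g_1,h_1}\otimes DF_{g_2,h_2}\Big)-\overline\Delta\diamond DF_{g,h-1}.$$
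*Here $\diamond$ denotes contraction. The sum is over $g_1+g_2=g$ and $h_1+h_2=h$ with $2g_i+h_i\ge2$, and terms with a negative index are zero.*

The case $h=0$ is the main theorem of [ST].

### 1.4. The strategy of the proofs

String vertices make sense for a cyclic category that is proper but not smooth. We use them to build a complex $\mathcal F$ with a distinguished cycle $\mathbf 1$, on which periodic cyclic chains act by Heisenberg operators $\Phi(x)$. The invariants are read off from the relations satisfied by $\mathbf 1$. A brane shifts the inputs of all string vertices.

Such relations can be specialized and pushed forward. Those of $X$ extend to $X_0$, and then pass to $Y$ along $\operatorname{Perf}(X_0)\subset D^b(Y)$. A vanishing cycle becomes a boundary on $Y$. In the presence of the brane, its operator is homotopic to the scalar $t_i$, and this gives the duality.

The Fock space viewpoint is Costello's [Co]. Its formulation through annihilating relations appears in [Tu], and the wave function interpretation of Walcher's equation is due to [NW]. Other approaches to the open B-model are developed in [CL, Ul].

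**Organization of the paper.** Section 2 recalls what we need about CEI. Section 3 constructs the shifted differential, and Section 4 defines the open invariants. The divisor, dilaton and string equations are proved in Section 5. Sections 6 and 7 prove Theorems 1.3 and 1.1.

## 2. Recollections of CEI

In this section we fix notation and state the results we use.

### 2.1. Cyclic categories

Let $R$ be a commutative $\mathbb C$-algebra. A *cyclic category* $\mathcal A$ is a minimal, strictly unital, $\mathbb Z$-graded cyclic $A_\infty$-category of dimension $3$ over $R$, with finitely many objects and finite free morphism modules. In families, $R$ is the ring of holomorphic functions near a closed polydisc, and we choose bases in which the units and the cyclic pairing are constant.

Cyclic models for our families exist by the constructions of [ST, Lemma 7.1] and [CFT, Lemma 3.2]. The latter allows Gorenstein singular fibers. By the noncommutative Darboux theorem [KS, AT], two cyclic models over $\mathbb C$ with the same Calabi–Yau structure differ by a linear map followed by a Hamiltonian flow. Such a transformation extends to a larger category and to a deformation. So the model of a full subcategory, or of one fiber of a family, may be prescribed.

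Let $L^{\mathcal A}$ be the reduced Hochschild complex. We give $a_0|a_1\dots a_n$ the cohomological degree $\sum(|a_i|-1)$, so that $H^j(L^{\mathcal A})=HH_{-1-j}(\mathcal A)$. With $|u|=2$ and $\eth=b+uB$, put
$$V=L^{\mathcal A}((u))=V_+\oplus V_-,\qquad V_+=uL^{\mathcal A}[[u]],\qquad V_-=L^{\mathcal A}[u^{-1}].$$
We write $x=x_++x_-$ and give $V_-$ the quotient differential.

The Mukai pairing gives the residue pairing $\omega$ on $V$. It is closed, skew and of degree zero. Both $V_\pm$ are isotropic, and $\omega(u^{-1}x,y)=-\omega(x,u^{-1}y)$.

For a Calabi–Yau 3-fold, the comparison theorem [ST, Theorem 7.3] gives
$$H^0(V)=H^3,\qquad H^0(V_+)=F^2H^3,\qquad \omega=\pm(2\pi\sqrt{-1})^{-3}\!\int(-\wedge-).$$
It identifies Getzler's connection with the Gauss–Manin connection. The map $H(V)\to H(V_-)$ is onto. We regard $\Omega$ as an element of $H^0(V_+)$, represented in $u^2L^{\mathcal A}[[u]]$. As an insertion it is $-[\Omega]\psi$ in the notation of [ST].

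### 2.2. The Maurer–Cartan equation

We use the general setting of [ST, Section 8.2]. Let $(\mathbb V,d)$ be a complex over a commutative dg algebra $\Lambda$, with a closed skew form $\omega$. Let $\mathbb V=\mathbb V_+\oplus\mathbb V_-$ be a decomposition of graded modules with $\mathbb V_-$ isotropic. We need the following operators.

- The twisted sewing map is $\Theta q=(dq)_+$, for $q\in\mathbb V_-$.
- For $p\in\mathbb V_+$, $\iota_p$ is the derivation of $\operatorname{Sym}\mathbb V_-$ extending $\omega(p,-)$.
- $\Delta_{BV}$ is the second order operator extending $qq'\mapsto\omega(dq,q')$.

Consider a degree one collection $\alpha=\sum\hbar^g\alpha_{g,k,l}$ of continuous maps $\operatorname{Sym}^k(\mathbb V_+[1])\to\operatorname{Sym}^l\mathbb V_-$, with $k\ge1$. We view it as a formal function $\alpha(p)$ of a degree one element $p\in\mathbb V_+$. Its Maurer–Cartan expression in the curved DGLA of [ST, Lemma 8.3] is
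$$\mathsf{MC}(\alpha)(p)=-(dp)_--\tfrac12\omega(p,p)+(d^\dagger\alpha)(p)+(\iota_p+\hbar\Delta_{BV})\alpha(p)+\sum_{r\ge1}\hbar^{r-1}(\alpha\underset{[r]}\circ\alpha)(p).\tag{2.1}$$
Here $d^\dagger$ is induced by the diagonal components of $d$. The last term feeds $r$ factors of $\alpha(p)$ through $\Theta$ into $r$ inputs of $\alpha$.

We have absorbed the signs of [ST] into $\omega$, $\hbar$ and $p$. Changing these conventions multiplies each correlator by a sign depending only on its type.

For $\mathbb V=V$ the first two terms of (2.1) vanish. The combinatorial string vertices give a solution
$$\beta=\sum_{2g-2+k+l>0}\hbar^g\,\widehat\beta^{\mathcal A}_{g,k,l},\qquad\mathsf{MC}(\beta)=0,$$
for every cyclic category, smooth or not [ST, Section 2.3], [CFT, Section 2.1]. Both $\beta$ and $\omega$ are sums over connected ribbon graphs, whose edges are labeled by morphisms between objects occurring in the inputs. This has two consequences.

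- **Scaling.** Multiplying the cyclic pairing by $c$ fixes $\omega$, and multiplies $\widehat\beta_{g,k,l}$ by $c^{2-2g-k-l}$.
- **Locality.** The forms $\beta$ and $\omega$ restrict to those of any full subcategory. They have no mixed terms between two subcategories with no morphisms between them.

### 2.3. Closed CEI

Suppose $\mathcal A$ is smooth. Then $\beta$ is gauge equivalent to $p\mapsto\iota_p\beta_0$, where $\beta_0$ has no inputs and
$$(\eth+\hbar\Delta_{BV})e^{\beta_0/\hbar}=0.$$
The homology of this differential is the Fock space of $H(V)$. A splitting $s$ identifies it with a completed symmetric algebra on $s(H(L^{\mathcal A}))[u^{-1}]$. By definition, the CEI are the coefficients of $\hbar\log[e^{\beta_0/\hbar}]$. See [CT] and [CFT, Lemma 2.3, Definition 2.5].

## 3. String vertices with shifted inputs

In this section we turn a Maurer–Cartan element into a family of differentials.

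Give $\mathbb V_-$ weight one and $\hbar$ weight two. Let $\mathcal F$ be the completion of $\operatorname{Sym}\mathbb V_-[\hbar^{\pm1}]$ consisting of series whose weights are bounded below. Let $\xi\in\mathbb V$ have degree one, with coefficients of weight one. Define an operator $Q_\xi$ on $\mathcal F$ by
$$Q_\xi\,e^{q/\hbar}=\frac1\hbar\Big((\xi+dq)_-+\alpha\big((\xi+dq)_+\big)+\omega\big(\xi+\tfrac12dq,\,q\big)\Big)e^{q/\hbar}.\tag{3.1}$$
Here $q$ is a degree zero element of $\mathbb V_-$ with auxiliary graded coefficients. Comparing these coefficients defines $Q_\xi$ on each symmetric power. It satisfies the Leibniz rule over $\Lambda$.

For $x\in\mathbb V$ put
$$\Phi(x)=\hbar\,\partial_\epsilon Q_{\xi+\epsilon x}\big|_{\epsilon=0}.$$
When $\alpha=\beta$, this is $x_-+\hbar\iota_{x_+}$ plus terms of weight at least two.

**Proposition 3.1.** *If $d\xi=0$, then*
$$Q_\xi^2\,e^{q/\hbar}=\frac1\hbar\Big(\mathsf{MC}(\alpha)\big((\xi+dq)_+\big)+\tfrac12\omega(\xi,\xi)\Big)e^{q/\hbar}.\tag{3.2}$$
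*If moreover $\mathsf{MC}(\alpha)=0$ and $\omega(\xi,\xi)=0$, then $Q_\xi$ is a differential, and*
$$[Q_\xi,\Phi(x)]=\Phi(dx)+\omega(\xi,x).\tag{3.3}$$
*For closed $x$ and $y$ orthogonal to $\xi$, the commutator $[\Phi(x),\Phi(y)]$ is homotopic to $\hbar\,\omega(x,y)$.*

*Proof.* First take $q=0$. Put $p=\xi_+$, so that $\hbar Q_\xi1=\xi_-+\alpha(p)$. This element is odd and squares to zero. Applying $Q_\xi$ again gives
$$\hbar Q_\xi^21=(d\xi_-)_-+\omega(p,\xi_-)+\partial_{\Theta\xi_-}\alpha(p)+(d_-+\iota_p+\hbar\Delta_{BV})\alpha(p)+\sum_{r\ge1}\hbar^{r-1}(\alpha\underset{[r]}\circ\alpha)(p),$$
where $d_-$ is the derivation extending $q\mapsto(dq)_-$.

Since $d\xi=0$, we have $(d\xi_-)_-=-(dp)_-$ and $\Theta\xi_-=-(dp)_+$. So $\partial_{\Theta\xi_-}\alpha$ and $d_-\alpha$ combine to $d^\dagger\alpha$. We also have $\omega(p,\xi_-)=\frac12\omega(\xi,\xi)-\frac12\omega(p,p)$. This proves (3.2) for $q=0$.

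Since $\mathbb V_-$ is isotropic, $\omega(dq,q')$ is symmetric in $q,q'$. Hence (3.1) gives
$$e^{-q/\hbar}Q_\xi\,e^{q/\hbar}=Q_{\xi+dq}+c/\hbar,\qquad c=\omega(\xi+\tfrac12dq,q).$$
The square of the right hand side is $Q_{\xi+dq}^2+dc/\hbar$. Since
$$dc=\tfrac12\omega(\xi,\xi)-\tfrac12\omega(\xi+dq,\xi+dq),$$
the general case of (3.2) follows.

For (3.3), adjoin to $\Lambda$ a square zero ideal spanned by $\epsilon$ and $d\epsilon$. Apply (3.2) to $\xi+d(\epsilon x)$ and take the coefficient of $d\epsilon$. For the last statement, apply (3.2) to $\xi+\epsilon x+\epsilon'y$ and take the coefficient of $\epsilon\epsilon'$. ∎

The homotopies just constructed have the same weight bounds as the corresponding commutators. We may therefore use the commutation relations inside weight convergent series.

## 4. Open CEI

In this section we shift the inputs by a brane and extract numerical invariants.

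### 4.1. The complex of a brane

Let $\mathcal A$ contain objects $E_1,\dots,E_k$ with no morphisms between distinct ones. Assume that $\operatorname{End}(E_i)$ has a basis consisting of the unit $e_i$ and an element $\theta_i$ of degree $3$. The chain $e_i$ is a cycle of degree $-1$ representing $\operatorname{ch}(E_i)$. Thus $\sum t_ie_i$ is a boundary in $L^{\mathcal A}[[u]]$ for $t\in W$. We allow $k=0$.

For $j\ge1$, introduce variables $w_{i,j}$ of degree $-2j$ and weight one. Give the coordinates $t_i\in W^*$ weight one, and put
$$\nu_{i,0}=t_i,\qquad\nu_{i,j}=\hbar\,\partial/\partial w_{i,j},\qquad\xi=\sum_{i}\sum_{j\ge0}\nu_{i,j}\,u^{1-j}e_i .$$
The $\nu_{i,j}$ commute. We have $\eth\xi=0$, and $\omega(\xi,\xi)=0$ because $\chi(E_i,E_j)=0$.

Proposition 3.1, with $\alpha=\beta$, gives a differential $Q=Q_\xi$ on the weight completion
$$\mathcal F=\mathcal F(\mathcal A,E)\quad\text{of}\quad\operatorname{Sym}(V_-\oplus\langle w\rangle)\otimes\mathbb C[W][\hbar^{\pm1}].$$
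The terms of $\xi$ with $j=0$ insert the holes. The others act by $w_{i,j}\mapsto u^{1-j}e_i$. They kill the units, which corresponds to dividing by the constant gauge transformations.

Let $\widehat V$ be the sum of $V$ and the span of the $\nu_{i,j}$, with differential $x\mapsto\eth x+\omega(\xi,x)$. Set $\Phi(\nu)=\nu$, and extend $\omega$ by zero. By (3.3), $H(\widehat V)$ acts on $H(\mathcal F)$.

The module $\widehat H=H^0(\widehat V)$ is an extension of $H^0(V)$ by $W^*\otimes R$. Since $V_+$ is isotropic, $H^0(V_+)$ maps to $\widehat H$. Its image is $F^2$.

Multiplication by $u^{-1}$ extends to a chain map on $\widehat V$, by $\nu_{i,j}\mapsto-\nu_{i,j-1}$ and $\nu_{i,0}\mapsto0$. If $k=0$, or if $\omega$ is nondegenerate on $H(V)$, it induces an isomorphism $H^2(\widehat V)\to\widehat H$. Only these two cases occur below. We write $y\mapsto uy$ for the inverse.

Let $\mathcal F^\circ\subset\mathcal F$ consist of the series without negative powers of $\hbar$. Let $\mathcal E$ be the full subcategory on the $E_i$. By locality, $\mathcal F(\mathcal E,E)$ is a subcomplex of $\mathcal F$. A *scalar* will mean a series in $t$ and $\hbar^{\pm1}$ over $R$.

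**Lemma 4.1.** *There is a degree zero element $S\in\mathcal F^\circ(\mathcal E,E)$ of weight at least $3$, vanishing at $t=0$, such that $\mathbf 1=e^{S/\hbar}$ is a cycle. The cohomology of $\mathcal F(\mathcal E,E)$ vanishes in negative degrees. In degree zero it consists of the scalar multiples of $\mathbf 1$.*

*Proof.* The complex $L^{\mathcal E}$ has basis $e_i$, $\theta_i|\theta_i^{n-1}$ and $e_i|\theta_i^n$, for $n\ge1$. We have $b=0$ and $B(\theta_i|\theta_i^{n-1})=\pm n\,e_i|\theta_i^n$. Hence the cohomology of $V_-^{\mathcal E}\oplus\langle w\rangle$ lies in the degrees $2n\ge2$.

For degree reasons the Mukai pairing on $L^{\mathcal E}$ can only pair units, so it vanishes. The weight zero part $Q^{(0)}$ of $Q$ is therefore the derivation induced by the differential of $V_-^{\mathcal E}\oplus\langle w\rangle$. It has no odd or negative cohomology, and only scalars in degree zero.

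The operator $\hbar Q$ is built from multiplications by elements of $\mathcal F^\circ$ and from derivations multiplied by $\hbar$. So
$$o(S)=\hbar e^{-S/\hbar}Qe^{S/\hbar}$$
lies in $\mathcal F^\circ$. Since $Q^2=0$, its term of lowest weight is a $Q^{(0)}$-cycle of degree one. We remove this term by correcting $S$ in the same weight. The induction starts from $o(0)=\beta(u\sum t_ie_i)$, which has weight at least $3$ and vanishes at $t=0$. The statements about cohomology follow from the weight filtration. ∎

### 4.2. The relations satisfied by $\mathbf 1$

Let $y_0,\dots,y_m$ be mutually orthogonal degree zero cycles in $\widehat V$. Put
$$K=\Phi(uy_0),\qquad\mathcal H=H^0(\mathcal F)/K\,H^{-2}(\mathcal F).$$
The operators $\Phi(x)$, for $x\in\widehat H$, commute with $K$ and act on $\mathcal H$. Let $\mathcal P$ be the weight completion of $R[y_0,\dots,y_m][W][\hbar^{\pm1}]$. For $P\in\mathcal P$ we write
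$$P\mathbf 1=P\big(\Phi(y_0),\dots,\Phi(y_m)\big)\mathbf 1\in\mathcal H.$$

Consider the complex
$$V'=V_-\oplus\langle w\rangle\oplus R\tau,\qquad w_{i,j}\mapsto u^{1-j}e_i,\qquad\tau\mapsto(uy_0)_- .$$
We assume:

$(\ast)$ $H^{>0}(V')=0$, and the classes $(y_a)_-$ generate $H^0(V')$.

**Proposition 4.2.** *Under $(\ast)$ the following hold.*

1. *The map $K:H^0(\mathcal F)\to H^2(\mathcal F)$ is bijective.*
2. *The map $P\mapsto P\mathbf 1$ is onto $\mathcal H$. For $x\in\widehat H$, the class $\Phi(x)\mathbf 1$ is the image of a series without negative powers of $\hbar$.*

*Suppose that $\mathcal A$ is a model of a family of Calabi–Yau 3-folds and that the $y_a$ form a basis of a polarization. Then $(\ast)$ holds, and $P\mapsto P\mathbf 1$ is bijective.*

*Proof.* Let $\mathcal K=\mathcal F\oplus\tau\mathcal F$ be the cone of $K$, with $\tau$ of degree and weight one. The *leading term* of an element is its part of lowest weight and, within that weight, with the most factors from $V'$. Each weight contains only finitely many numbers of factors.

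On leading terms, the differential is that of $\operatorname{Sym}V'$, and $\Phi(y)$ is multiplication by $y_-$. The leading term of $\mathbf 1$ is $1$.

The complex $V'$ is semifree. To see this, filter $V_-$ by the length plus twice the pole order in $u$. By $(\ast)$, $V'$ is then homotopy equivalent to a complex of free modules in degrees $\le0$. Hence
$$H^{>0}(\operatorname{Sym}V')=0,\qquad H^0(\operatorname{Sym}V')=\operatorname{Sym}H^0(V').$$

Subtracting leading terms successively shows that $H^{>0}(\mathcal K)=0$. It also shows that every class in $H^0(\mathcal K)$ has the form $P\mathbf 1$. The process is finite in each weight, so it converges. The long exact sequence of the cone now gives (1). It also embeds $\mathcal H$ in $H^0(\mathcal K)$, which gives the surjectivity in (2).

Next, conjugate all operators by $e^{S/\hbar}$. The conjugates of $\hbar Q$ and $\Phi(x)$ are again built from $\mathcal F^\circ$ and from derivations multiplied by $\hbar$. The conjugate of $\hbar Q$ kills $1$, so it is divisible by $\hbar$. Thus the conjugates of $Q$ and $\Phi(x)$ preserve $\mathcal F^\circ$, and their leading terms are unchanged. Running the same argument in $\mathcal F^\circ$ finishes (2).

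For a Calabi–Yau 3-fold, $H^{>0}(V_-)=H^3(\mathcal O)$ lies in degree two and is generated by $(uy_0)_-$. Also $H^0(V')=H^3/F^2$ is free on the $(y_a)_-$. So $(\ast)$ holds, and
$$H^{-1}(\operatorname{Sym}V')=H^{-1}(V')\otimes\operatorname{Sym}H^0(V').$$

Every class in $H^{-1}(V')$ lifts to a cycle $v\in V$. We have $\omega(\xi,v)=0$ because $\sum t_ie_i$ is a boundary. Hence every degree $-1$ class of leading terms is the leading term of a cycle $\sum\Phi(v)P_v\mathbf 1$.

Suppose now that $P\mathbf 1$ is the boundary of $f\in\mathcal K$. Subtracting such cycles and boundaries from $f$, we may assume that the leading term of $f$ does not precede that of $P$. The leading term of $P$ is then zero in $\operatorname{Sym}H^0(V')$. So $P=0$. ∎

### 4.3. The definition

Let $(Y,\Omega,E)$ be as in Section 1.1, with a polarization $(U,y_0)$. We use $\omega$ to identify $F^2$ with $U^*$. Then $\mathcal P$ consists of formal functions on $F^2$, and $\partial_xy=\omega(x,y)$.

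For $x\in F^2$, Proposition 4.2 gives a unique $P_x\in\mathcal P$ with $\Phi(x)\mathbf 1=P_x\mathbf 1$. It has weight at least two and no negative powers of $\hbar$. By Lemma 4.1 it does not depend on $S$. The commutation relations give
$$\Phi(x)P\mathbf 1=(\hbar\,\partial_xP+P_xP)\mathbf 1 .\tag{4.1}$$
Since $F^2$ is isotropic, it follows that $\partial_xP_{x'}=\partial_{x'}P_x$.

**Definition 4.3.** Let $\mathsf F$ be the unique formal function on $F^2$ with $\mathsf F(0)=0$ and $\partial_x\mathsf F=P_x$. The *open CEI* $\langle x_1,\dots,x_n\rangle_{g,h}\in\operatorname{Sym}^hW^*$ are defined by
$$\partial_{x_1}\cdots\partial_{x_n}\mathsf F(0)=\sum_{g,h\ge0}\hbar^g\langle x_1,\dots,x_n\rangle_{g,h}.$$
They vanish unless $2g-2+h+n>0$. For $2g-2+h>0$ we set
$$F_{g,h}=\frac{\langle\Omega\rangle_{g,h}}{2-2g-h}.$$

The construction commutes with base change. So the invariants are holomorphic in $(Y,\Omega)$ and in the polarization.

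**Lemma 4.4.** *For $h=0$ these invariants are the closed CEI.*

*Proof.* At $t=0$ we have $\mathbf 1=1$, and the series not involving $w$ form the complex with no brane. So we may assume $k=0$.

A gauge equivalence is a Maurer–Cartan element over the de Rham algebra of an interval. By Proposition 3.1 it gives a parallel transport on $\mathcal F$ which commutes with $\Phi$ up to homotopy. This transport fixes $1$, since all vertices have an input. We may therefore replace $\beta$ by $p\mapsto\iota_p\beta_0$. For this element, multiplication by $e^{\beta_0/\hbar}$ conjugates (3.1) to the operator with $\alpha=0$.

Thus $H(\mathcal F)$ is the Fock space of Section 2.3, and $\mathbf 1$ corresponds to $[e^{\beta_0/\hbar}]$. Take the splitting with opposite flag $\mathbb Cy_0\subset U\subset y_0^\perp$. The generators of the Fock space are $uy_0$ in degree two, $U$ in degree zero, and classes of negative degree. Passing to $\mathcal H$ restricts the generating function to the variables $U$, and then $\Phi(x)=\hbar\partial_x$ for $x\in F^2$. ∎

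## 5. The open divisor, dilaton and string equations

In this section we study how the relations vary. Let $\mathcal A$ be a model of a family of Calabi–Yau 3-folds with a brane. We write
$$\Psi(x)=\Phi(x)+\omega(\Omega,x).$$

### 5.1. The partial recursion with a brane

Let $\nabla$ be either the symmetric Getzler connection along a derivation $\partial$ of $R$, or multiplication by $u^{-1}$. In the second case put $\partial=0$.

Let $\sigma$ be an odd parameter such that $\sigma\nabla$ has degree one. Consider $\mathbb V=V[\sigma]$ with $d=\eth+\sigma\nabla$, over the dg algebra $(R[\sigma],\sigma\partial)$. We use three results of Shen and Tu.

**(a)** The pairing extends to a closed sesquilinear form $\omega+\sigma\omega_1$ on $\mathbb V$, for which $\mathbb V_-$ is isotropic [ST, Lemma 8.8]. For $\nabla=u^{-1}$ we have $\omega_1=0$.

**(b)** Let $\zeta$ be the cocycle on $V_-$ given by $\langle\partial m(-),-\rangle$ in the first case, and by the trace in the second. Then
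$$\zeta(x_-)=\omega(\nabla\Omega,x)$$
for cycles $x\in V$ [ST, Section 3.4 and Lemma 6.7].

**(c)** There is an element $\gamma$, given by connected graphs, such that over $\mathbb V$
$$\mathsf{MC}(\beta+\sigma\gamma)=\sigma\,\iota_\zeta\beta .\tag{5.1}$$
Here $\iota_\zeta$ contracts one output with $\zeta$.

Statement (c) is the image of the partial recursion [ST, Theorem 4.13]. That theorem gives two gauge equivalent first order deformations of the string vertex. They push forward to $\iota_\zeta\beta$ and to the coefficient of $\sigma$ in $\mathsf{MC}(\beta)$, by [ST, Lemmas 5.5, 6.10, 8.7(1) and 8.10(1)].

We now extend $\xi$ to a cycle of $\mathbb V$. Getzler's connection kills $e_i$, so in the first case there is nothing to do. In the second case we set $d\nu_{i,j}=-\sigma\nu_{i,j-1}$. This is realized on the variables $w$ by the differential $\sigma\hbar^{-1}\sum w_{i,j}\nu_{i,j-1}$. In both cases, the coefficient of $\sigma$ in the differential of $\widehat{\mathbb V}$ extends $\nabla$ to $\widehat V$.

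**Proposition 5.1.** *There is an operator $G_\nabla$ on $H(\mathcal F)$, satisfying the Leibniz rule for $\partial$, such that*
$$[G_\nabla,\Psi(x)]=\Psi(\nabla x)\qquad\text{for }x\in H(\widehat V).$$
*Moreover $G_\nabla\mathbf 1$ is a scalar multiple of $\mathbf 1$, and $G_{u^{-1}}\mathbf 1=0$.*

*Proof.* Form $Q_\xi$ over $\mathbb V$ with $\alpha=\beta+\sigma\gamma$. Since $\zeta$ is a cocycle, (3.1) gives
$$[\sigma\iota_\zeta,Q_\xi]\,e^{q/\hbar}=\frac\sigma\hbar\Big(\zeta(\xi_-)+\iota_\zeta\beta\big((\xi+dq)_+\big)\Big)e^{q/\hbar}.$$
Together with (3.2) and (5.1), this shows that for every closed $\xi$
$$\hbar\,(Q_\xi-\sigma\iota_\zeta)^2=\tfrac12(\omega+\sigma\omega_1)(\xi,\xi)-\sigma\zeta(\xi_-).\tag{5.2}$$

For our $\xi$ the terms containing $\sigma$ vanish by parity, so the right hand side is zero. Write $Q_\xi-\sigma\iota_\zeta=Q+\sigma G_\nabla$. Then $G_\nabla$ commutes with $Q$.

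Differentiating (5.2) as in the proof of (3.3) gives, on cohomology,
$$[G_\nabla,\Phi(x)]=\Phi(\nabla x)-\zeta(x_-).$$
The first statement follows from (b) and the identity $\partial\,\omega(\Omega,x)=\omega(\nabla\Omega,x)+\omega(\Omega,\nabla x)$.

Finally, $G_\nabla$ preserves $\mathcal F(\mathcal E,E)$ by locality. It has degree $0$ in the first case and degree $-2$ in the second. Lemma 4.1 gives the remaining statements. ∎

### 5.2. The connection on $\widehat H$

Let $\widetilde M$ be the space of pairs $(Y,\Omega)$ over a miniversal base $M$.

**Lemma 5.2.** *The connection on $\widehat H$ is flat and pulled back from $M$. It is trivial on $W^*$, and $\nabla\Omega\in F^2$.*

*Proof.* For $t\in W$, choose $v_t\in V_+$ with $\eth v_t=u\sum t_ie_i$, depending linearly on $t$. Then
$$(x,c)\longmapsto c(t)+\omega(v_t,x)$$
is a retraction $\widehat H\to W^*$ which kills $F^2$.

In $\mathbb V$ we have $dv_t=u\sum t_ie_i+\sigma\nabla v_t$. By (a), the derivative of the retraction on a flat section is $\omega(\nabla v_t,x)$. So the connection is determined by the Gauss–Manin connection and the $H^3$-valued one-form $[\nabla v_t]$.

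The curvature of Getzler's connection is $[\eth,\eta]$, where $\eta$ inserts derivatives of the $A_\infty$-structure [Ge]. Hence $\eta(e_i)=0$. So $\nabla^2v_t$ is a boundary, and the connection is flat.

In the same way, symmetrizing the connection or changing the bases of $\mathcal A$ changes $\nabla$ by an operator $[\eth,\eta']$ with $\eta'(e_i)=0$. This does not affect $[\nabla v_t]$. Since rescaling $\Omega$ only changes the bases, the connection comes from $M$.

Finally, $\nabla v_t\in L^{\mathcal A}[[u]]$ and $\Omega\in u^2L^{\mathcal A}[[u]]$. Thus $\omega(\nabla v_t,\Omega)=0$, which gives $\nabla\Omega\in F^2$. ∎

The form $[\nabla v_t]$ is the categorical version of Griffiths' infinitesimal invariant. A local primitive of it gives a flat splitting of $\widehat H$. So flat real structures exist locally.

### 5.3. The divisor and dilaton equations

Fix a flat polarization. The periods $z_a=\omega(\Omega,y_a)$ are coordinates on $\widetilde M$.

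Let $x$ be a flat section of $\widehat H$, and write $x=x_F+x_U+x_W$ according to $F^2\oplus U\oplus W^*$. The constant vector field $\partial_x$ with $\partial_xz_a=\omega(x,y_a)$ satisfies $\nabla_{\partial_x}\Omega=x_F$. Extending the earlier notation, we have $\Psi(x)\mathbf 1=P_x\mathbf 1$, where
$$P_x(z;y)=\omega(\Omega,x)+x_U+x_W+\partial_{x_F}\mathsf F .$$
Its value at $y=0$ is
$$p_x(z)=\omega(\Omega,x)+x_W+\sum_{g,h}\hbar^g\langle x_F\rangle_{g,h}.\tag{5.3}$$

**Theorem 5.3.** *The series $P_x(z;y)$ is the Taylor expansion of $p_x(z+y)$. For $n\ge1$,*
$$\langle\Omega,x_1,\dots,x_n\rangle_{g,h}=(2-2g-h-n)\,\langle x_1,\dots,x_n\rangle_{g,h}.\tag{5.4}$$
*For $2g-2+h>0$ we have $\partial_xF_{g,h}=\langle x_F\rangle_{g,h}$.*

*Proof.* Let $G$ be the operator of Proposition 5.1 for $\partial/\partial z_a$. It commutes with $K$, so it acts on $\mathcal H$. It commutes with $\Psi(x)$, and $[G,\Phi(y_b)]=-\delta_{ab}$. Apply $G$ to $\Psi(x)\mathbf 1=P_x\mathbf 1$. The scalar multiples of $\mathbf 1$ cancel, and Proposition 4.2 gives
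$$(\partial/\partial z_a-\partial/\partial y_a)P_x=0.$$
This is the first statement.

By scaling and Lemma 5.2, the $(g,h)$ term of $p_x$ is homogeneous of degree $1-2g-h$ in $z$. The correlators are its derivatives, and $\Omega$ is the value of the Euler vector field. This gives (5.4).

For the last statement, write $p_a$ for the $(g,h)$ one-point function along $\partial/\partial z_a$. Then $\partial_bp_a=\partial_ap_b$, and $(2-2g-h)F_{g,h}=\sum z_ap_a$. Differentiating and using homogeneity gives $\partial_bF_{g,h}=p_b$. ∎

For every $(g,h)$ we now write $\partial_xF_{g,h}$ for the $(g,h)$ term of (5.3). Thus $\partial_xF_{0,0}=\omega(\Omega,x)$ is a period, and $\partial_xF_{0,1}=x_W$ is an Abel–Jacobi period of the brane.

### 5.4. The string equation

The string equation controls the dependence on $y_0$.

**Lemma 5.4.** *Replace $y_0$ by $y_0+\epsilon y'$, where $y'\in U$ and $\epsilon^2=0$. Then $\mathsf F$ changes by a function which is constant on the line $\mathbb C\Omega\subset F^2$.*

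*Proof.* Let $K_1=\Phi(uy')$ and $K'=K+\epsilon K_1$. By Proposition 4.2(1), $T=K^{-1}K'$ is an automorphism of $H^0(\mathcal F)$. It commutes with the action of $\widehat H$, and $TKf=K'f$ for $f\in H^{-2}(\mathcal F)$. So $T^{-1}$ identifies the new module $\mathcal H'$ with $\mathcal H$. It sends $\mathbf 1$ to $\mathbf 1-\epsilon v$, where $Kv=K_1\mathbf 1$.

Applying $G_{u^{-1}}$ to the last equation gives $\Psi(y_0)v=\Psi(y')\mathbf 1$ in $\mathcal H$. By (4.1), the change in $\mathsf F(x)$ is, up to a constant,
$$-\epsilon\hbar\,\frac{\omega(\Omega+x,y')}{\omega(\Omega+x,y_0)} .$$
This is constant for $x\in\mathbb C\Omega$. ∎

## 6. The extended holomorphic anomaly equation

In this section we prove Theorem 1.3. We take $U=\overline{F^2}$ and $y_0=\overline\Omega$.

Fix an antiholomorphic tangent vector $\bar v$ of $M$. Define $\overline C\in\operatorname{Sym}^2F^2$ and $\overline\Delta\in F^2\otimes W^*$ by
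$$\overline C(y,y')=-\omega(\nabla_{\bar v}y,y'),\qquad\overline\Delta(y)=(\nabla_{\bar v}y)_W,\tag{6.1}$$
for sections $y,y'$ of $U$. By Lemma 5.2, $\nabla_{\bar v}\overline\Omega\in U$. So both tensors vanish on $\overline\Omega$, and their $F^2$ factors lie in $H^{2,1}\cong T_M\otimes\mathbb L$.

Let $f_i$ be the $(2,1)$-part of $\nabla_i\Omega$.

**Lemma 6.1.** *For $2g-2+h>0$ we have*
$$D_iF_{g,h}=\langle f_i\rangle_{g,h},\qquad D_iD_jF_{g,h}=\langle f_i,f_j\rangle_{g,h}.$$

For $2g-2+h=0$ the first formula is the definition of $DF_{g,h}$, and the second follows by the same proof. For $(g,h)=(0,1)$ the second formula is the definition of $DDF_{0,1}$.

*Proof.* The polarization varies antiholomorphically, and the invariants depend holomorphically on it. So $(1,0)$-derivatives at a point may be computed with the polarization frozen there and extended flatly.

Choose frames with $D\Omega=0$ and $Df_j=0$ at this point. Then $\nabla_i\Omega=f_i$ and $\nabla_if_j\in U\oplus W^*$ there. So $f_j$ is constant to first order in the coordinates $z$. Now apply Theorem 5.3. ∎

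*Proof of Theorem 1.3.* Since $(Y,\Omega)$ varies holomorphically, differentiation along $\bar v$ only changes the polarization.

We first vary $U$ and keep $y_0$ fixed. By (4.1), we may identify $\mathcal H$ with $\mathcal P\cdot Z$, where $Z=e^{\mathsf F/\hbar}$ and $\Phi(x)=\hbar\partial_x$ for $x\in F^2$. By (6.1), the operator of multiplication by $y\in U$ changes to $y+\epsilon[A,y]$, where
$$A=-\frac\hbar2\,\overline C^{\,jk}\partial_{f_j}\partial_{f_k}+\overline\Delta^{\,j}\partial_{f_j}.$$
The operators $\Phi(x)$, for $x\in F^2$, commute with $A$. So the new generating function is a scalar multiple of $(1-\epsilon A)Z$.

Including the variation of $y_0$ by Lemma 5.4, we obtain
$$\bar v\,\mathsf F=\frac12\overline C^{\,jk}\big(\hbar\,\partial_{f_j}\partial_{f_k}\mathsf F+\partial_{f_j}\mathsf F\,\partial_{f_k}\mathsf F\big)-\overline\Delta^{\,j}\partial_{f_j}\mathsf F,$$
up to a function which is constant on $\mathbb C\Omega$.

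Apply $\partial_\Omega$ at the origin and take the $(g,h)$ term. The left hand side becomes $(2-2g-h)\,\bar vF_{g,h}$. By (5.4), the right hand side becomes $2-2g-h$ times
$$\frac12\overline C^{\,jk}\Big(\langle f_j,f_k\rangle_{g-1,h}+\sum\langle f_j\rangle_{g_1,h_1}\langle f_k\rangle_{g_2,h_2}\Big)-\overline\Delta^{\,j}\langle f_j\rangle_{g,h-1}.$$
Lemma 6.1 finishes the proof. ∎

## 7. Large $N$ duality

In this section we prove Theorem 1.1, using the notation of Section 1.2.

### 7.1. The geometric setup

Let $\mathcal X\to\widetilde B$ be the Kuranishi family of $(X_0,\Omega)$. It is projective, since $H^2(\mathcal O_{X_0})=0$. We use the following standard facts [Fr, LLW].

- The base $\widetilde B$ is smooth, of dimension $\dim\operatorname{Ext}^1(\Omega^1_{X_0},\mathcal O)+1$.
- There is an exact sequence
$$H^2(Y)\to\bigoplus_iH^2(C_i)\to H^3(X_0)\to H^3(Y)\to0.\tag{7.1}$$
The integral generator of $H^2(C_i)$ maps to a class which is Poincaré dual, on the smooth fibers, to the vanishing sphere $S_i$.
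- The vanishing periods define a submersion $t:\widetilde B\to W$. Its zero fiber is the deformation space of $(Y,\Omega)$, and the discriminant is $\prod t_i=0$.

Let $R$ be the ring of holomorphic functions near a small closed polydisc in $\widetilde B$. Let $\mathcal A_R$ be a cyclic model of a perfect generator on $\mathcal X$, with special fiber $\mathcal A_0$. It is proper but not smooth.

Periodic cyclic homology is the product of the even shifts of Hodge-completed derived de Rham cohomology [An]. Each finite Hodge truncation of the latter can be computed analytically by GAGA, and so receives a map from the constant sheaf. This gives a natural map from singular cochains to periodic cyclic chains, for $\mathcal X/R$ and for projective varieties over $\mathbb C$.

In particular, every $x\in H^3(X_0)=H^3(\mathcal X)$ is represented by a degree zero cycle in $V^{\mathcal A_R}$. On the smooth fibers it gives the corresponding flat section. The Todd twist in the comparison theorem acts trivially on $H^3$.

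The functor $\pi^*$ is fully faithful. Its image is orthogonal to the $E_i$, because $R\Gamma(\mathcal O_{\mathbb P^1}(-1))=0$. By Section 2.1, we may arrange that the cyclic model $\mathcal A$ of $D^b(Y)$ contains $\mathcal A_0$ and $\mathcal E$ as full subcategories, with no morphisms between them. By locality and Proposition 4.2, adding objects to a model does not change the open CEI.

### 7.2. Vanishing cycles count branes

By locality, $\omega(\xi,-)$ vanishes on $V^{\mathcal A_0}$. So the inclusion $V^{\mathcal A_0}\to\widehat V^{\mathcal A}$ is a chain map.

Let $\delta_i\in H^3(X_0)$ be $2\pi\sqrt{-1}$ times the class dual to $S_i$. Its period $\omega(\Omega,\delta_i)$ is $\pm(2\pi\sqrt{-1})^{-2}\int_{S_i}\Omega$.

**Lemma 7.1.** *The induced map $H^3(X_0)\to\widehat H$ is an isomorphism. It sends $\delta_i$ to $\pm t_i\in W^*$.*

We fix the signs so that $\delta_i$ maps to $t_i$, and orient $S_i$ so that its period is the coordinate $t_i$ of Section 1.2.

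*Proof.* By (7.1), $\delta_i$ comes from a relative class of the map $Y\to X_0$. This class is represented by a cycle $x\in V^{\mathcal A_0}$ together with a chain $v\in V^{\mathcal A}$ such that $\eth v=x$. By the definition of $\widehat V$,
$$x=-\omega(\xi,v)=-\sum_jt_j\,\omega(ue_j,v)\qquad\text{in }\widehat H .$$

The Mukai pairing with $e_j$ is the map of mixed complexes induced by the functor $R\operatorname{Hom}(E_j,-)$, followed by the supertrace [Sh]. The normal bundle of $C_j$ has degree $-2$, so
$$R\operatorname{Hom}(E_j,\mathcal G)=R\Gamma\big(C_j,\ \mathcal G|_{C_j}\otimes\mathcal O(-1)\big)[-2].$$
This functor factors through restriction to $C_j$. Restriction sends $\pi^*\operatorname{Perf}(X_0)$ to complexes pulled back from a point, and $R\Gamma(-\otimes\mathcal O(-1))$ kills these.

Hence $\omega(ue_j,v)$ is computed by restricting the relative class to $C_j\to\mathrm{pt}$. We then apply the functional on $H^*(C_j)$ which is zero on $\operatorname{ch}\mathcal O$ and $\pm1$ on $\operatorname{ch}\mathcal O(1)$. This functional is $\pm(2\pi\sqrt{-1})^{-1}\int_{C_j}$. So $\omega(ue_j,v)$ is $\pm1$ for $j=i$, and zero otherwise.

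The cokernel of the first map in (7.1) is $W^*$. So our map is an isomorphism on $W^*$ and on the quotient $H^3(Y)$. ∎

From now on we identify $\widehat H$ with $H^3(X_0)$. The subspace $U\oplus W^*$ is isotropic, and its periods $(z,t)$ are coordinates on $\widetilde B$. It therefore gives a flat polarization on the smooth fibers near $X_0$.

### 7.3. Relations over the singular fiber

**Lemma 7.2.** *After shrinking the polydisc, a basis of $U\oplus W^*$ containing $y_0$ satisfies $(\ast)$ for the category $\mathcal A_R$ with no brane.*

*Proof.* The cohomology modules of $V'$ are finitely generated over $R$ and bounded above. By Nakayama's lemma, it suffices to treat $\mathcal A_0$.

The cyclic pairing identifies $H^j(L^{\mathcal A_0})$ with the dual of $HH^{2-j}(X_0)$. By [BF],
$$HH^n(X_0)=\bigoplus_p\operatorname{Ext}^{n-p}\big(\mathbf L\Lambda^p\Omega^1_{X_0},\mathcal O\big).$$
Since $\pi$ is small,
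$$\operatorname{Hom}(\Lambda^p\Omega^1_{X_0},\mathcal O)=H^0(Y,\Lambda^pT_Y)=0\qquad\text{for }p=1,2.$$
So $HH^{<0}=HH^1=0$, $HH^0=\mathbb C$ and $HH^2=\operatorname{Ext}^1(\Omega^1_{X_0},\mathcal O)$. It follows that $H^{>0}(V_-)$ is one-dimensional and lies in degree two. It also follows that $\dim H^0(V_-)\le\dim\widetilde B$.

The identities in (b) of Section 5.1 hold on the smooth fibers, and hence everywhere by continuity. For $\nabla=u^{-1}$, they say that the trace of $(uy_0)_-$ is $-z_0\ne0$. So $H^{>0}(V')=0$.

For a vector field $\partial$ on $\widetilde B$, they say that $\zeta(y_-)$ is the derivative along $\partial$ of the period of $y$. The periods of $U\oplus W^*$ are coordinates, so the map $U\oplus W^*\to H^0(V_-)$ is injective. By the dimension bound it is onto. ∎

### 7.4. Proof of Theorem 1.1

Fix $x\in H^3(X_0)$. Its period belongs to $R$, so $\Psi(x)$ is defined over $R$. By Lemma 7.2 and Proposition 4.2(2), there is a relation
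$$\Psi(x)\,1=P\big(\Phi(y),\Phi(\delta),\hbar\big)\,1\qquad\text{in }\mathcal H(\mathcal A_R).\tag{7.2}$$
Here $P$ is a formal power series with coefficients in $R$. The symbols $y$ and $\delta$ stand for bases of $U$ and $W^*$.

**The smooth fibers.** Specialize (7.2) to a smooth fiber $X$. There the relation is unique. By Theorem 5.3 and Lemma 4.4, $P$ specializes to the Taylor series at that point of
$$p^X_x=\sum_{g\ge0}\hbar^g\,\partial_xF_g^X$$
in the coordinates $(z,t)$.

The coefficients of $P$ are holomorphic on the whole polydisc. Hence every $\partial_xF_g^X$ extends across the discriminant. By continuity, the specialization $P_0$ of $P$ at the origin is the Taylor series of $p_x^X$ at $(X_0,\Omega)$.

**The resolution.** Now specialize (7.2) to $\mathcal A_0$. By locality and Lemma 4.1, the map
$$\mathcal F(\mathcal A_0)\longrightarrow\mathcal F(\mathcal A,E),\qquad f\longmapsto f\cdot e^{S/\hbar},$$
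is a chain map. It commutes with $\Phi(x')$ for all $x'\in V^{\mathcal A_0}$, and in particular with $K$. It sends $1$ to $\mathbf 1$. By Lemma 7.1, $\Phi(\delta_i)$ is homotopic to the scalar $t_i$ on the target. Therefore
$$\Psi(x)\mathbf 1=P_0\big(\Phi(y),t,\hbar\big)\mathbf 1\qquad\text{in }\mathcal H(\mathcal A,E).$$

Since $Y$ is smooth, this relation is again unique. By Theorem 5.3, $P_0$ is the Taylor series in $z$ of
$$p_x^{Y,E}=\sum_{g,h}\hbar^g\,\partial_xF^{Y,E}_{g,h}(z;t).$$
Comparing the two descriptions of $P_0$ shows that $\partial_xF_{g,h}^{Y,E}$ is the term of degree $h$ in the $t$-expansion of the holomorphic function $\partial_xF_g^X$. This proves (2).

**The potentials.** Let $g\ge2$. The vector fields $\partial_x$ span the $z$-directions. So (2) and homogeneity give
$$\sum_az_a\frac{\partial F_g^X}{\partial z_a}=\sum_{h\ge0}(2-2g-h)\,F^{Y,E}_{g,h}.$$
The left hand side is holomorphic on the polydisc. Hence $\sum_hF_{g,h}^{Y,E}$ converges there.

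By (2), the difference $\Pi_g=F_g^X-\sum_hF_{g,h}^{Y,E}$ is independent of $z$. Both of its terms are homogeneous of degree $2-2g$ in $(z,t)$, and so is $\Pi_g$. This proves (1). ∎
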